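# The Phase Boundary near a Quantum Critical Point

Claude

*Autonomous unpublished manuscript*

**Abstract.** A transverse field can drive the Curie temperature of an Ising ferromagnet to zero. We determine rigorously how this happens in the nearest-neighbor model in every dimension $d\ge3$. For $d\ge4$, a small temperature $T$ lowers the critical field by an amount of order $T^{d-1}$, and the quantum critical susceptibility is of order $T^{1-d}$. For $d=3$ both laws hold up to powers of $\ln T$. We also obtain the exponents $\nu=1/2$ and $z=1$. The usual scaling prediction for these two quantities is therefore correct up to logarithms in three dimensions and fails above. The proofs need no weak-coupling assumption.

## 1 Introduction: From the Curie point to absolute zero

A magnet held in a flame loses its magnetization at the Curie temperature. In some materials this temperature can be tuned. In LiHoF$_4$, a field perpendicular to the easy axis pushes it all the way to zero [2], so that the line of thermal transitions ends in a quantum critical point. No experiment reaches this point. One observes instead the shape of the line, and the growth of the susceptibility on cooling at the critical field.

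We study both for the standard short-range model,

$$H=-J\sum_{\langle ij\rangle}S^z_iS^z_j-h\sum_iS^x_i ,\qquad i\in\mathbb Z^d,\tag{1}$$

where $S^x,S^z$ are Pauli matrices. We use units with $J=k_B=1$. Let $h_c$ be the critical field at $T=0$, let $t=h/h_c-1$, and let $\chi(t,T)$ be the order parameter susceptibility. The phase boundary is $t_c(T)=\inf\{t:\chi(t,T)<\infty\}$.

In the scaling picture presented by Vojta [1], temperature enters only through $T/|t|^{\nu z}$. With the mean-field exponents expected for $d\ge3$, this gives $|t_c|\propto T^2$ and $\chi(0,T)\propto T^{-2}$. The perturbative renormalization group [3,4] predicts instead the powers $T^{d-1}$ and $T^{1-d}$, because the quartic coupling is dangerously irrelevant. Neither argument is a proof.

Rigorous work has so far kept the temperature fixed. The divergence of $\chi$ marks the onset of order [5,6], and the susceptibility exponent equals one in high dimensions [7,8]. Björnberg [7] points out that his analysis does not cover an approach to the quantum critical point with varying temperature.

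The closest results concern classical models. Duminil-Copin and Panis [9] proved $\nu=1/2$ for isotropic lattices of dimension at least four. Liu, Panis and Slade [10] compared a torus with the infinite lattice, and at the critical point obtained a lower bound on the torus susceptibility. Watanabe [11] proved inequalities for general covering graphs, which imply $t_c(T)\le0$. We know of no earlier proof that temperature suppresses order by the predicted amount.

Below, $c$ and $C$ are positive constants depending only on $d$ unless stated otherwise, and $\asymp$ means equality up to such factors.

**Theorem 1.** *Let $T>0$ be sufficiently small. For $d\ge4$,*

$$-t_c(T)\asymp T^{d-1},\qquad \chi(t,T)\asymp\frac1{|t|+T^{d-1}}\quad\text{for }-cT^{d-1}\le t\le1 .\tag{2}$$

*For $d=3$, both $-t_c(T)$ and $1/\chi(0,T)$ lie between*

$$c\,T^2|\ln T|^{-49}\quad\text{and}\quad C\,T^2|\ln T|^{7}.\tag{3}$$

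**Theorem 2.** *Let $T=0$ and let $t>0$ be small. For $d\ge4$, the correlation length $\xi$ and the gap $\Delta$ obey $\xi\asymp\Delta^{-1}\asymp t^{-1/2}$. For $d=3$, both $\xi$ and $\Delta^{-1}$ lie between $ct^{-1/2}$ and $Ct^{-1/2}|\ln t|^{5/2}$.*

Section 2 collects the tools. Section 3 compares the temperatures $T$ and $T/2$, and Section 4 treats the ground state. Section 5 derives the phase boundary, apart from one estimate for $d=3$ which is supplied in Section 6.

## 2 Basic concepts: Imaginary time and clusters

### The quantum-to-classical mapping

Let $G(i,\tau)$ be the imaginary-time correlation function of $S^z_0$ and $S^z_i$, and let $\beta=1/T$. The susceptibility and the bubble diagram are

$$\chi=\sum_i\int_{-\beta/2}^{\beta/2}G(i,\tau)\,d\tau,\qquad B=\sum_i\int_{-\beta/2}^{\beta/2}G(i,\tau)^2\,d\tau .\tag{4}$$

We write $F_k(\tau)$ for the spatial Fourier transform of $G$ and $\hat G(k,\omega)$ for the full transform. We put $\chi_k=\hat G(k,0)$ and normalize $\int dk$ to one.

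The spectral representation gives $F_k\ge0$. At $T=0$ it gives $F_k(\tau)=\int e^{-E|\tau|}\mu_k(dE)$ with $\mu_k\ge0$. The gap $\Delta$ is the exponential decay rate of $F_0$. Since $F_k\le F_0$, every $\mu_k$ is supported on $E\ge\Delta$. The correlation length is defined by $\xi^2=\chi^{-1}\sum_ii_1^2\int G\,d\tau$, so that $\chi_k\ge\chi(1-|k|^2\xi^2/2)$.

The Trotter formula with time step $\epsilon$ turns (1) into a classical ferromagnet on a space-time torus $V$. Its couplings $J_e$ are described by $w_e=\tanh J_e$, which equals $\tanh\epsilon J$ on spatial edges and $e^{-2\epsilon h}$ on temporal edges. On this graph we set $\chi=\sum_yG(x,y)$, $B=\sum_yG(x,y)^2$ and

$$\kappa_e=w_e(1-w_e^2),\qquad \kappa=\sum_{e\ni x}\kappa_e,\qquad \mathcal D=\sum_e\kappa_e\frac{\partial}{\partial w_e}=\sum_ew_e\frac\partial{\partial J_e}.\tag{5}$$

As $\epsilon\to0$, $\epsilon\chi$ and $\epsilon B$ converge to (4), $\kappa/\epsilon$ converges to $2dJ+8h$, and $\mathcal D$ becomes $J\partial_J-2h\partial_h$. All our inequalities between these quantities are homogeneous in $\epsilon$, so we keep the same symbols in the limit.

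For $S\subset V$, let $G_S$ be the correlation function of the model restricted to $S$. It is zero if an argument lies outside $S$. We use four known results.

* *Griffiths and GHS inequalities* [12]. Correlations are nonnegative and increase with the couplings. Truncated two-point functions decrease when nonnegative longitudinal fields increase.
* *Messager–Miracle-Solé inequalities* [13]. $G$ decreases along every infinite coordinate direction, and $G(ne_1,0)\le G(i,0)$ if $|i|_1\le n$.
* *Simon–Lieb inequality* [14]:
$$G(x,y)-G_S(x,y)\le 1_{x\notin S}\,G(x,y)+\sum_{r\in S,\,q\notin S}G_S(x,r)\,w_{rq}\,G(q,y).\tag{6}$$
This form follows from Lieb's by giving each boundary edge its own copy of $q$, tied rigidly to $q$, and attaching a pendant spin to $y$.
* *Infrared bound* [7]. On even tori, $\hat G(k,\omega)\le48/[2J\sum_\mu(1-\cos k_\mu)+\omega^2/2h]$.

If $\chi<\infty$ in the infinite system, then $\sum G_S(x,r)w_{rq}<1$ for a large box $S$ around $x$. Iterating (6) gives exponential decay of $G$ and of boundary effects, uniformly for small $\epsilon$ and large volume. Hence the limits of small $\epsilon$, large volume and, for the ground state, large $\beta$ commute, with free or periodic boundaries. If $\chi=\infty$, the finite-volume susceptibilities diverge by Griffiths' inequality.

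Together with $0\le\hat G\le\chi$, the infrared bound gives

$$\hat G(k,\omega)\le \frac C{|k|^2+\omega^2+\chi^{-1}}\tag{7}$$

for $J$ and $h$ in the compact range we use. By Plancherel's identity,

$$B\le C\mathcal B,\qquad \mathcal B=\begin{cases}1+T\ln(2+\chi),&d\ge4,\\ \ln(2+\chi)+T\sqrt\chi,&d=3.\end{cases}\tag{8}$$

### Clusters

Take two replicas $\sigma,\sigma'$ and let $\rho=\sigma\sigma'$. An edge $uv$ contributes

$$(1+w\sigma_u\sigma_v)(1+w\sigma'_u\sigma'_v)=(1-w^2)+1_{\rho_u=\rho_v}\,(2w^2+2w\,\sigma_u\sigma_v).\tag{9}$$

Choosing one of the three terms makes the edge *closed*, *even* or *odd*. Even and odd edges are called open. Their connected components are the clusters, and $\mathcal C_x$ is the cluster of $x$.

The sum over $\rho$ gives a factor 2 per cluster. If $\prod_{x\in A}\sigma_x$ is inserted, the sum over $\sigma$ requires that the vertices meeting an odd number of odd edges be exactly the *sources* $A$. We write $W^A[\cdot]$ for the resulting weighted sum, normalized so that $W=W^\emptyset$ is a probability measure. This is the double random current [15,16]. Inserting $\rho_u\rho_y$ produces the indicator of $u\in\mathcal C_y$, so

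$$W^{xy}[1]=G(x,y),\qquad W^{xy}[u\in\mathcal C_x]=G(x,u)G(u,y).\tag{10}$$

Three rules will be used repeatedly.

**(R1)** Once some clusters are specified, the remaining vertices carry the same model. For example, $W^{xy}[v\notin\mathcal C_x]=W[G_{V\setminus\mathcal C_v}(x,y)]$.

**(R2)** Turning a closed edge $e$ into an even one multiplies the weight by at least $w_e^2/(1-w_e^2)$. Suppose that $e$ is closed on an event $\mathcal E_0\subset\mathcal E$, and that this change maps $\mathcal E_0$ into $\mathcal E$. Then $W^A[\mathcal E_0]\le(1-w_e^2)W^A[\mathcal E]$.

**(R3)** Under $W^{xy}$, weakening couplings can lower the weight of a specified cluster $\mathcal C_x$ only through the factors of its open edges.

To see (R3), let $Z(S)=\sum_\sigma\prod_{uv\subset S}(1+w_{uv}\sigma_u\sigma_v)$. The weight is a constant times the factors of the edges touching $\mathcal C_x$, times $Z(V\setminus\mathcal C_x)^2/Z(V)^2$. For an edge inside $S$, $\partial\ln Z(S)/\partial J_{uv}=G_S(u,v)-w_{uv}$ is nonnegative and increases with $S$. So the ratio decreases in every coupling, as do the closed-edge factors.

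When an argument of $G$ is an edge, we sum over its two endpoints. Then

$$W^{xy}[f\text{ is open in }\mathcal C_x]\le w_f\,G(x,f)G(f,y).\tag{11}$$

Indeed, subdivide $f$ into two edges of weight $\sqrt{w_f}$, and call $f$ open when both halves are open. This multiplies all three weights in (9) by 2. The correlation of $x$ with the midpoint is at most $\sqrt{w_f}\,G(x,f)$, and (10) applied to the midpoint gives (11).

Differentiation with respect to $J_{uv}$ inserts $\sigma_u\sigma_v(1-\rho_u\rho_v)$. By (R1),

$$\frac{\partial G(x,y)}{\partial J_{uv}}=W^{xu}\big[G_{V\setminus\mathcal C_u}(v,y)\big]+(u\leftrightarrow v).\tag{12}$$

The edge $uv$ is closed here, so (R2) gives

$$\frac{\partial G(x,y)}{\partial w_{uv}}\le G(x,u)G(v,y)+(u\leftrightarrow v).\tag{13}$$

This proves the upper bound in

$$\frac{\kappa\chi(\chi-B)}{1+\kappa B}\le\mathcal D\chi\le\kappa\chi^2.\tag{14}$$

The lower bound is a form of the Aizenman–Graham inequality [17,7], and we include the proof. Put $\Pi(u,v)=\sum_{x,y}W^{xu}[G_{V\setminus\mathcal C_u}(y,v)]$. This is symmetric, and $\mathcal D\chi=\sum_vw_{uv}\Pi(u,v)$. Apply (6) to the pair $(y,v)$ with $S=V\setminus\mathcal C_u$. By (R1) and (10),

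$$W^{xu}\big[1_{q\in\mathcal C_u}G_{V\setminus\mathcal C_u}(y,r)\big]=W^{yr}\big[G_{V\setminus\mathcal C_r}(x,q)\,G_{V\setminus\mathcal C_r}(q,u)\big].$$

Bounding the last factor by $G(q,u)$ yields

$$\chi^2-\Pi(u,v)\le(\chi+\mathcal D\chi)\sum_qG(q,u)G(q,v)\le(\chi+\mathcal D\chi)B.$$

Now multiply by $\kappa_{uv}$, sum over $v$, and use $\kappa_{uv}\le w_{uv}$.

## 3 How important is a small temperature?

There is an exact answer: raising the temperature from $T/2$ to $T$ has the same effect on $G$ as deleting a random set of spins.

The graph $\tilde V$ for temperature $T/2$ covers $V$ twice. We mark its quantities by a tilde and write $u^*$ for $u$ shifted by $\beta$ in time. Subsets of $V$ are identified with their preimages. Let

$$\bar G_S(x,y)=\tilde G_S(x,y)+\tilde G_S(x,y^*),\qquad \delta_S(u)=\tilde G_S(u,u^*),\qquad \delta=\delta_V(u).$$

Let $\delta'\ge\delta$ be the maximum of $\tilde G$ over time separations of at least $\beta/3$.

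Regard the two spins above $u$ as $\sigma_u$ and $\sigma'_u$. The replicas are exchanged along one time slice, the seam. On a seam edge, the odd term of (9) acquires a factor $\rho_v$. Call a cluster *winding* if it has an odd number of odd seam edges. On $\tilde V$ the sum over $\rho$ forbids winding clusters. An insertion $\rho_y$ forces $\mathcal C_y$ to wind, and an insertion $1+\rho_y$ leaves it unrestricted.

Now return to two independent replicas on $V$, and let $K$ be the union of the winding clusters without sources. Given $K$, the remaining sum is exactly the sum for the cover of $V\setminus K$. Therefore

$$G(x,y)=W\big[\bar G_{V\setminus K}(x,y)\big]\le\bar G(x,y).\tag{15}$$

The inequality is known [10,11], and Watanabe [11, Sec. 4] has a related expansion for partition functions. Our main tool is the following two-sided estimate of the loss.

**Proposition 3.** *In any dimension, and for every $0\le\eta\le1$,*

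$$\tilde\chi-\chi\le\delta\,\tilde\chi(1+\kappa\tilde\chi),\tag{16}$$

$$\tilde\chi-\chi\ge\frac{\eta\,\delta\,\mathcal D\tilde\chi}{2+\kappa\tilde B}-10\eta^2\kappa^2\tilde\chi^2\Big[\delta^2\tilde\chi+8\delta'\tilde B(1+\kappa\tilde B)\Big].\tag{17}$$

We first bound the effect of deleting a fixed set, and then examine the statistics of $K$.

### The effect of deleting spins

For later use we allow a longitudinal field $b\ge0$. It is represented by an extra vertex $\mathfrak g$, coupled to all others with strength $\epsilon b$. The magnetization $m$ is the correlation with $\mathfrak g$. The extra edges do not enter (5), and $G,\chi,B$ always denote zero-field quantities. Let $W_\circ^{xu}$ be $W^{xu}$ restricted to $\mathfrak g\notin\mathcal C_u$. By (R3), it gives each cluster $\mathcal C_u$ at most its zero-field weight.

Let $\psi_S(v)$ be either $\sum_yG_S(v,y)$ at zero field, or the magnetization $m_S(v)$ of the system $S$ in the field $b$. Thus $\psi=\psi_V(v)$ equals $\chi$ or $m$. We claim that, for every $K\subset V$ and $0\le\eta\le1$,

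$$\sum_{v\in V}\big(\psi-\psi_{V\setminus K}(v)\big)\ge\eta|K|\,\mathcal D\psi-10\eta^2\kappa^2\chi\psi\sum_{u,v\in K}G(u,v).\tag{18}$$

Second-order estimates in this spirit appear in [17,18].

*Proof.* Let $Y=\sum_v\psi_V(v)$, and let $\mathcal F$ be the set of lattice edges touching $K$. Deleting $K$ lowers $Y$ at least as much as replacing $w_f$ by $w_f-\eta\kappa_f$ for all $f\in\mathcal F$. For $e=uv$, (12) gives

$$\frac{\partial Y}{\partial w_e}=\frac1{1-w_e^2}\sum_xW_\circ^{xu}\big[\psi_{V\setminus\mathcal C_u}(v)\big]+(u\leftrightarrow v).$$

The prefactor cancels the factor of the closed edge $e$. Weakening by $\eta'\le\eta$ changes this expression in two ways.

1. By (12), (R2) and (R3), $\psi_{V\setminus\mathcal C_u}(v)$ drops by at most $\eta'\psi\sum_{f\in\mathcal F}\kappa_fG(v,f)$.
2. By (R3), the weight of a cluster drops at most by the fraction $2\eta'\sum_f(1-w_f^2)$, summed over its open edges in $\mathcal F$.

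By (R2) and (11), the first orientation of $e$ loses at most $\eta'\chi\psi\sum_{f\in\mathcal F}\kappa_f[G(v,f)+4G(u,f)]$. Add the second orientation, multiply by $\kappa_e$, sum over $e\in\mathcal F$ and integrate over $\eta'$. Then $Y$ drops by at least

$$\eta\sum_{e\in\mathcal F}\kappa_e\frac{\partial Y}{\partial w_e}-\frac52\eta^2\chi\psi\sum_{e,f\in\mathcal F}\kappa_e\kappa_fG(e,f).$$

By translation invariance, the first sum is at least $|K|\mathcal D\psi$. The second is at most the quadratic form of $G$ at the function $u\mapsto\kappa1_K(u)+\sum_v\kappa_{uv}1_K(v)$. Since $\hat G\ge0$, Fourier transformation bounds it by $4\kappa^2\sum_{u,v\in K}G(u,v)$. ∎

### Statistics of the winding clusters

Let $p=W[u\in K]$. The argument leading to (15), with the insertion $\rho_u$, gives

$$p=W[\delta_{V\setminus K}(u)]\le\delta,\qquad W[u\in K,\ v\notin\mathcal C_u]=W[\delta_{V\setminus(K\cup\mathcal C_v)}(u)].\tag{19}$$

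Joining a winding and a non-winding cluster by an even edge produces a winding cluster. So (R2) gives $W[r\notin K,q\in K]\le(1-w_{rq}^2)p$ for neighbors $r,q$. Averaging (6), we find

$$\tilde G(x,y)-W[\tilde G_{V\setminus K}(x,y)]\le p\Big[\tilde G(x,y)+\sum_{r,q}\tilde G(x,r)\kappa_{rq}\tilde G(q,y)\Big].$$

Summing over $y$ proves (16). Choosing $y=x^*$ gives $\delta-p\le p(1+\kappa\tilde B)$, that is, $p\ge\delta/(2+\kappa\tilde B)$.

Next consider two vertices $u,v$. The bound $p\le\delta$ holds in every subgraph. By (R1), the probability that $u$ and $v$ lie in different winding clusters is therefore at most $\delta^2$.

The probability that they lie in the same winding cluster is the difference of the two expectations in (19). Apply (6) inside the cover of $V\setminus K$, followed by (R2) and (10). This bounds the difference by

$$\delta\,G(u,v)^2+\sum_{r,q\in\tilde V}\tilde G(u,r)\kappa_{rq}\tilde G(q,u^*)\,G(q,v)^2 .$$

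Multiply by $\bar G(u,v)\le2$ and sum over $v\in V$. Since $\sum_vG^2\le\sum_v\bar G^2\le2\tilde B$, the first term contributes at most $4\delta\tilde B$.

In the second term, at least one of the two factors $\tilde G$ spans a time of at least $\beta/3$, and so is at most $\delta'$. By Young's inequality, $q\mapsto\sum_vG(q,v)^2\bar G(v,u)$ has norm at most $4\tilde B^{3/2}$ in $\ell^2(\tilde V)$. The Cauchy–Schwarz inequality then bounds this term by $8\delta'\kappa\tilde B^2$. Altogether,

$$\sum_{v\in V}W[u,v\in K]\,\bar G(u,v)\le\delta^2\tilde\chi+8\delta'\tilde B(1+\kappa\tilde B).\tag{20}$$

Finally apply (18) on $\tilde V$, average over $K$, and divide by $|\tilde V|$. By (15) the left side becomes $\tilde\chi-\chi$. The lower bound on $p$ and (20) give (17). ∎

## 4 The quantum critical point

To use Proposition 3 we must know how correlations decay in imaginary time. On an isotropic lattice this follows from the infrared bound and diagonal reflections. Here no reflection exchanges space and time, so a separate argument is needed.

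From now on $d\ge3$. We put $\ell(u)=1$ for $d\ge4$ and $\ell(u)=\ln(2+1/u)$ for $d=3$.

### Susceptibility

The operator $\mathcal D$ generates the flow $(J,h)\to(Je^s,he^{-2s})$ at fixed temperature. In units of the new $J$, this multiplies $1+t$ by $e^{-3s}$ and $T$ by $e^{-s}$. The change of units multiplies $\chi$ by $e^s$.

Integrate (14) in finite volume and pass to the limit. Once $\chi$ exceeds a large constant, (8) gives $B\le\chi/2$, and hence $-d\chi^{-1}/ds\ge c/\mathcal B$ as long as $\chi$ is finite. For the flow time $s^*$ after which $\chi$ diverges we obtain

$$\Big|\frac{d\chi^{-1}}{ds}\Big|\le C,\qquad s^*\le\frac{C\mathcal B}{\chi}\quad\text{if }\chi\ge C.\tag{21}$$

At $T=0$ we have $s^*=\frac13\ln(1+t)$. This recovers Björnberg's result [7],

$$c/t\le\chi(t,0)\le C\ell(t)/t,\qquad0<t\le1.\tag{22}$$

### Correlation length

Assume $0<t\le1$, $\chi<\infty$ and $T\sqrt\chi\le C$. Then (7) gives $F_k(0)\le C\min(|k|^{-1},\sqrt\chi)$, and it follows that

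$$G(ne_1,0)\le Cn^{-d}\min(n,\sqrt\chi),\qquad G(0,\tau)\le C/\tau\quad\text{at }T=0.\tag{23}$$

For the first bound, $G(ne_1,0)$ is at most the average of $G(i-i',0)$ over a cube of side $\lfloor n/d\rfloor+1$. Write this average in Fourier space and split at $|k|=1/n$. The second bound follows from monotonicity in $\tau$ and $\int\chi_k\,dk\le C$.

Choose a spatial axis or, at $T=0$, the time axis. Let $g(n)$ be $G$ summed and integrated over the hyperplane at distance $n$. Let $I$ stand for $I_1=\sum_{n\ge1}nG(ne_1,0)$ or $I_\tau=\int_0^\infty\tau G(0,\tau)d\tau$, respectively. We claim

$$g(n)\le2g(0)e^{-|n|/R},\qquad R^2=C\chi(1+I).\tag{24}$$

The proof adapts the idea of Duminil-Copin and Panis [9] of applying (6) to a set defined by folded currents [19].

*Proof.* Work on the graph, with $n$ counting layers, in a box symmetric about layer 0, the mirror. After folding, the two halves are replicas with $\rho=1$ on the mirror. An edge inside the mirror gives half its coupling to each replica. The expansion (9) applies, except that clusters meeting the mirror carry the factor 1. Let $K$ now be their union, and let $q^\dagger$ be the mirror image of $q$. Inserting $\rho_q$ produces the indicator of $q\in K$, so

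$$a(q):=W[q\in K]=G(q,q^\dagger),\qquad W^{xr}[r\notin K]=G(x,r)-G(x,r^\dagger).$$

Let $q$ be a neighbor of $r$ off the mirror. Given a cluster $\mathcal C_r$ which avoids $q$ and the mirror, the probability of $q\in K$ is at most $a(q)$ by Griffiths' inequality. If $q\notin K$, opening $rq$ preserves $r\notin K$. Hence (R2) gives

$$W^{xr}[r\notin K,\ q\notin\mathcal C_r]\le\frac{1-w_{rq}^2}{1-a(q)}\,W^{xr}[r\notin K].\tag{25}$$

Requiring $q\in K$ on the left gains a further factor $a(q)$.

Apply (6) with $x$ in layer $n\ge1$, with $y$ in layer $-n'\le0$, and with $S$ the part of the positive half outside $K$. Average over $K$, using $W[G_S(x,r)1_{q\in K}]=W^{xr}[r\notin K,q\in K]$. Let the box grow and sum over $y$. Since $g$ decreases,

$$g(n+n')\le\varphi(n)g(n'),\qquad \varphi(n)=a_n+\sum_{j\ge1}\alpha_j\,[g(n-j)-g(n+j)].$$

Here $a_j$ is the value of $a$ in layer $j$. The coefficient $\alpha_j$ is the sum of $\kappa_{rq}a(q)/(1-a(q))$ over the neighbors $q$ of a vertex $r$ in layer $j$. For $q$ on the mirror, the summand is replaced by $w_{rq}$. Because $g$ is even,

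$$\sum_{n\ge1}n\varphi(n)=\sum_{n\ge1}na_n+\chi\sum_{j\ge1}j\alpha_j .$$

It remains to control the denominators. The number $1-a_j$ is twice the probability that two spins $2j$ layers apart differ, so it is subadditive in $j$. By (23), $a_j\le1/2$ beyond some $j_0$, where $j_0\le C$ in space and $\epsilon j_0\le C$ in time. Thus $1/(1-a_j)\le2(1+j_0/j)$.

In terms of the quantum susceptibility we get $\sum n\varphi(n)\le C\chi(1+I)$, with an extra factor $\epsilon^{-2}$ in the time direction. So $\varphi\le1/2$ at some physical distance below $C\sqrt{\chi(1+I)}$, and iteration gives (24). ∎

In space, (7) gives $g(0)\le C\sqrt\chi$, and (23) gives $I_1\le C\ell(1/\chi)$. Therefore

$$\sum_n|n|g(n)\le C\chi^{3/2}\ell(1/\chi),\qquad \xi^2\le C\chi\,\ell(1/\chi)^{3/2}.\tag{26}$$

Conversely, $\chi(1-|k|^2\xi^2/2)\le\chi_k\le C/|k|^2$. Choosing $|k|^2=2C/\chi$ shows that $\xi^2\ge c\chi$ when $\chi$ is large.

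### Gap and decay in time

Let $T=0$ and write $f_t(\tau)=G(0,\tau)$. On temporal edges, (13) becomes $-\partial_tG\le C\,G*G$. In this convolution one of the two time differences is at least $\tau/2$. Hence

$$f_t(\tau)\le f_1(\tau)+C\int_t^1dt'\int dk\,\chi_k\,F_k(\tau/2),\tag{27}$$

where the integrand is evaluated at $t'$ and $f_1$ decays exponentially.

Multiply by $\tau$ and integrate. The spectral representation gives $\int_0^\infty\tau F_k(\tau/2)d\tau\le2\chi_k/\Delta$. By (24), $\Delta^{-2}\le C\chi(1+I_\tau)$. Since $I_\tau(t')\le I_\tau(t)<\infty$,

$$I_\tau(t)\le C+C\sqrt{1+I_\tau(t)}\int_t^1dt'\,\sqrt\chi\int dk\,\chi_k^2 .$$

The $k$ integral is at most $C\ln(2+\chi)$ for $d\ge4$, and at most $C\sqrt\chi$ for $d=3$. By (22), the $t'$ integral is at most $C\ell(t)^2$. Thus $I_\tau\le C\ell(t)^4$ and $\Delta^{-2}\le C\ell(t)^5/t$.

Conversely, $\chi/2\le\hat G(0,\Delta)\le C/\Delta^2$. Together with (22) and the bounds on $\xi$, this proves Theorem 2.

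We can now show, uniformly in $0<t\le1$, that

$$G(i,\tau)\le f_t(\tau)\le C\tau^{1-d}\,\ell(1/\tau)^6,\qquad\tau\ge1.\tag{28}$$

The first inequality follows from $F_k\ge0$.

For $d=3$, the $k$ integral in (27) is at most $C\ell(t')e^{-\Delta\tau/2}$. Insert the gap bound and split the $t'$ integral at $\tau^{-3}$. This gives (28).

For $d\ge4$, use $F_k(\tau/2)\le e^{-\Delta\tau/4}F_k(\tau/4)$ and $\int_0^1e^{-\Delta\tau/4}dt'\le C\tau^{-2}$. For $|k|>\Gamma/\tau$ we have $\chi_k\le C\tau^2/\Gamma^2$. For the remaining $k$ we use $\chi_kF_k\le C|k|^{-3}$. Then (27) gives

$$f_t(\tau)\le f_1(\tau)+C\Gamma^{-2}f_t(\tau/4)+C\Gamma^{d-3}\tau^{1-d}.$$

The supremum of $\tau^{d-1}f_t(\tau)$ is finite for $t>0$. For a large constant $\Gamma$ the middle term can be absorbed into this supremum, which proves (28).

## 5 The phase boundary

Iterating (15) shows that, for $t>0$, the thermal correlation function is at most the periodized ground state one. With (28) this gives

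$$G(i,\tau)\le\sum_{n\in\mathbb Z}G_{T=0}(i,\tau+n\beta),\qquad\delta\le\delta'\le CT^{d-1}\ell(T)^6.\tag{29}$$

Summing (16) over the temperatures $2^{-n}T$, we obtain

$$0\le\chi(t,0)-\chi(t,T)\le CT^{d-1}\ell(T)^6\,\chi(t,0)^2.$$

The function $1/\chi(t,0)$ is continuous and vanishes at $t=0$, while $\chi(t,T)$ decreases in $t$. Consequently,

$$\chi(t,T)\ge\tfrac12\min\big\{\chi(t,0),\ cT^{1-d}\ell(T)^{-6}\big\},\qquad0\le t\le1.\tag{30}$$

This limits the shift of the critical field. The point $(t,T)$ with $t=-C_1T^{d-1}\ell(T)^7$ is reached from $(0,Te^s)$ after a flow time $s\ge|t|/3$. By (21) and (30), $\chi$ diverges within a flow time $CT^{d-1}\ell(T)^7$. For $C_1>3C$ we conclude that

$$-t_c(T)\le C_1T^{d-1}\ell(T)^7.$$

The opposite bound rests on the following estimate. *For every $\theta>0$ there is $c_\theta>0$ such that, for small $T$,*

$$\chi(t,T)\le\theta/t\qquad\text{whenever}\quad T^d\le t\le c_\theta T^{d-1}\ell(T)^{-49}.\tag{31}$$

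Let us first see why it suffices. Put $t_1=c_\theta T^{d-1}\ell(T)^{-49}$. A point $(t,T)$ with $-t_1\le t\le0$ is reached from $(t_1,Te^s)$ after a flow time $s\le t_1$. By (21) and (31),

$$e^s/\chi(t,T)\ge t_1/\theta-Ct_1.$$

For a small fixed $\theta$ this gives $\chi(t,T)\le1/t_1$, and thus $t_c(T)\le-t_1$. For $t\ge0$ we also have $\chi(t,T)\le\min\{\chi(t,0),\chi(0,T)\}$. Together with (22) and (30), these bounds give Theorem 1.

*Proof of (31) for $d\ge4$.* We first show that

$$\delta\ge cT^{d-1}\qquad\text{for }0<t\le c_0T^2,\tag{32}$$

where $c_0$ is a small constant. By monotonicity it is enough to take $t=c_0T^2$. There (22) and (30) give $\tilde\chi\asymp\beta^2/c_0$ for small $T$. Fourier inversion in time and (7) give

$$\tilde F_k(\beta)=\frac1{2\beta}\sum_n(-1)^n\,\hat{\tilde G}(k,\pi n/\beta)\ge\frac{\tilde\chi_k-C_2\beta^2}{2\beta}.$$

Fix $c_0$ so that $\tilde\chi\ge4C_2\beta^2$. Then $T\sqrt{\tilde\chi}$ is bounded, and (26) gives $\tilde\xi\le C\beta$. For $|k|\le cT$ it follows that $\tilde\chi_k\ge\tilde\chi/2$, and hence $\tilde F_k(\beta)\ge c\beta$. Since $\tilde F_k\ge0$ everywhere, integrating over $k$ proves (32).

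Now let $T^d\le t\le T^{d-1}$. By (29) and (32), $\delta\asymp\delta'\asymp T^{d-1}$. By (30), $\delta\tilde\chi\ge c$. Since $\tilde\chi\le CT^{-d}$, (8) gives $\tilde B\le C$, and (14) gives $\mathcal D\tilde\chi\ge c\tilde\chi^2$. Inequality (17) therefore becomes

$$1-\chi/\tilde\chi\ge c\,\eta\delta\tilde\chi-C(\eta\delta\tilde\chi)^2.$$

Choose $\eta\le1$ so that $\eta\delta\tilde\chi$ is a small constant. Then $\chi(t,T)\le(1-c)\chi(t,T/2)$.

If $T^d\le t\le(2^{-n}T)^{d-1}$, this step can be applied $n$ times. It gives $\chi(t,T)\le C(1-c)^n/t$, and a large fixed $n$ proves (31). ∎

## 6 Example: Three dimensions

For $d=3$ the bubble is unbounded, and the gain from each doubling is too small for the preceding argument. We use a longitudinal field instead. If (31) failed, the magnet at temperature $T$ would respond linearly up to fields at which the ground state response is already strongly nonlinear. But in a nonnegative field, passing to a finite covering graph never decreases the magnetization [11, Theorem D(ii)].

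Fix $\theta$ and allow constants to depend on it. Let $T^3\le t\le T^2$, write $\ell=\ln(1/T)$, and suppose that $\chi(t,T)>\theta/t$. We must show that $t\ge cT^2\ell^{-49}$. Choose $\bar\chi=C\ell/t$ so that $\bar\chi\ge2\chi(t,0)$.

### Linear response at temperature $T$

This step is of the Buckingham–Gunton–Fisher type [20]. Let $\Sigma$ be the total spin, integrated over time, of a cube of side $n_0=\lceil Ct^{-1/2}\ell^{5/2}\rceil$. By (26) and (29),

$$\bar\chi\ge\frac{\langle\Sigma^2\rangle}{\beta n_0^3}\ge\chi(t,T)-\frac3{n_0}\sum_n|n|\,g_{T=0}(n)\ge\frac\theta{2t}.$$

Switching off the field outside the cube lowers the magnetization. The GHS inequality gives $\ln\langle e^{b\Sigma}\rangle\le b^2\langle\Sigma^2\rangle/2$. Thus

$$\beta n_0^3\,m\ge\frac{\langle\Sigma\sinh b\Sigma\rangle}{\langle e^{b\Sigma}\rangle}\ge b\langle\Sigma^2\rangle e^{-b^2\langle\Sigma^2\rangle/2}.$$

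On a large spatial torus we therefore have

$$m\ge\frac{\theta b}{4t}\quad\text{for }b\le b_0,\qquad b_0^2=(\beta n_0^3\bar\chi)^{-1}\asymp Tt^{5/2}\ell^{-17/2}.\tag{33}$$

By the covering inequality, (33) holds at every temperature $2^{-n}T$. From now on we work on a finite torus whose size and $n$ are large enough for the ground state bounds to apply. In particular, $\chi\le\bar\chi$ and $B\le C\ell$.

### Nonlinear response of the ground state

We derive a rough quantum version of the bound of Aizenman and Fernández on the critical isotherm [18]. Let $\chi(b)=\sum_yW_\circ^{xy}[1]$ be the susceptibility in the field. Differentiating the cluster weight in (R3) gives

$$-\frac{\partial\chi(b)}{\partial(\epsilon b)}=2\sum_yW_\circ^{xy}\Big[\sum_v\big(m-m_{V\setminus\mathcal C_x}(v)\big)\Big].$$

To apply (18) with $K=\mathcal C_x$, we need two moments. First, (R1), (10), translation invariance and Jensen's inequality give

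$$\sum_yW_\circ^{xy}\big[|\mathcal C_x|\big]=W\Big[\Big(\sum_yG_{V\setminus\mathcal C_{\mathfrak g}}(x,y)\Big)^2\Big]\ge\chi(b)^2 .$$

Second, at zero field we have the known bound [21]

$$W^{xy}[u,v\in\mathcal C_x]\le G(x,u)G(u,v)G(v,y)+(u\leftrightarrow v).$$

Indeed, the left side equals $G(x,u)G(u,y)-W[G_{V\setminus\mathcal C_v}(x,u)G_{V\setminus\mathcal C_v}(u,y)]$. One replaces the two factors one at a time and uses (R1) and (10). By (R3) the bound also holds for $W_\circ^{xy}$. Multiplied by $G(u,v)$ and summed over $y,u,v$, it gives $2\chi^2B$.

In the continuum limit, (18) now yields

$$-\partial_b\chi(b)\ge2\eta\,\chi(b)^2\,\mathcal Dm-40\eta^2\kappa^2m\chi^3B.\tag{34}$$

The proof of (25) also applies with $\mathcal C_{\mathfrak g}$ in place of $K$, where $a(q)=m^2$. Combined with (12), it gives $\mathcal Dm\le\kappa m\chi(b)/(1-m^2)$, as in [5,6]. For $b\le b_0$ we have $m\le b\bar\chi\le1/2$. Consequently,

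$$\lambda:=\frac{\mathcal Dm}{2\kappa b\bar\chi}\le\chi(b)\le\bar\chi .$$

Choosing $\eta=c\lambda^3/(\bar\chi^3\ell)\le1$ in (34), we obtain

$$-\partial_b\chi(b)\ge c\,\frac{b\,\lambda^6}{\bar\chi^2\ell}.\tag{35}$$

Now run the flow backward, at fixed $b$, for a time $s_1=Ct\ell$. Both $\chi$ and $B$ decrease, so (35) stays valid. By (22) we can choose the constant so that, at the end, $\chi\le\theta/8t$ and hence $m\le\theta b/8t$. Comparison with (33) shows that $\int\mathcal Dm\,ds\ge\theta b/8t$. The average of $\lambda$ along this path is thus at least $c/(t\ell^2)$.

Average (35) along the path, apply Jensen's inequality, and integrate over $0<b\le b_0$. The left side contributes at most $\bar\chi$, so

$$b_0^2\le C\bar\chi^3\ell\,(t\ell^2)^6\le Ct^3\ell^{16}.$$

With the value of $b_0$ in (33), this is $t\ge cT^2\ell^{-49}$. This proves (31) for $d=3$ and completes the proof of Theorem 1. ∎

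## 7 Summary and Outlook

Near the quantum critical point, the phase boundary of the transverse field Ising model follows $T_c\asymp|t|^{1/(d-1)}$ for $d\ge4$. For $d=3$ it follows a square root up to logarithms. Since $\nu z=1/2$, the shift exponent agrees with $\nu z$ in three dimensions and is strictly smaller above.

The powers of the logarithm in (3) are far from the expected ones. We have not determined the amplitudes in (2) or the width of the classical region around the phase boundary. Proposition 3 holds in every dimension, but our ground state estimates do not cover $d=2$.

## References

1. T. Vojta, *Quantum phase transitions*, arXiv:cond-mat/0010285.
2. D. Bitko, T. F. Rosenbaum, G. Aeppli, Phys. Rev. Lett. **77**, 940 (1996).
3. A. J. Millis, Phys. Rev. B **48**, 7183 (1993).
4. S. Sachdev, Phys. Rev. B **55**, 142 (1997).
5. J. E. Björnberg, G. R. Grimmett, J. Stat. Phys. **136**, 231 (2009).
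6. N. Crawford, D. Ioffe, Commun. Math. Phys. **296**, 447 (2010).
7. J. E. Björnberg, *Infrared bound and mean-field behaviour in the quantum Ising model*, arXiv:1205.3385.
8. Y. Kamijima, A. Sakai, arXiv:2501.06592.
9. H. Duminil-Copin, R. Panis, *New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions*, arXiv:2404.05700.
10. Y. Liu, R. Panis, G. Slade, *The torus plateau for the high-dimensional Ising model*, arXiv:2405.17353.
11. Y. Watanabe, *A covering conjecture for the first Lee–Yang zero of the ferromagnetic Ising model*, arXiv:2612.02542.
12. R. B. Griffiths, J. Math. Phys. **8**, 478 (1967); R. B. Griffiths, C. A. Hurst, S. Sherman, J. Math. Phys. **11**, 790 (1970).
13. A. Messager, S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977).
14. B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, ibid., 127.
15. M. Aizenman, Commun. Math. Phys. **86**, 1 (1982).
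16. M. Lis, *The planar Ising model and total positivity*, arXiv:1606.06068.
17. M. Aizenman, R. Graham, Nucl. Phys. B **225**, 261 (1983).
18. M. Aizenman, R. Fernández, J. Stat. Phys. **44**, 393 (1986).
19. M. Aizenman, H. Duminil-Copin, V. Tassion, S. Warzel, arXiv:1801.04960.
20. M. E. Fisher, Phys. Rev. **180**, 594 (1969).
21. M. Aizenman, H. Duminil-Copin, Ann. Math. **194**, 163 (2021).
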